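\documentclass[11pt,leqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage[totalheight=22 true cm, totalwidth=14 true cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{open}[thm]{Open question}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\def\cA{{\mathcal A}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cH{{\mathcal H}}
\def\cI{{\mathcal I}}
\def\cJ{{\mathcal J}}
\def\cL{{\mathcal L}}
\def\cM{{\mathcal M}}
\def\cO{{\mathcal O}}
\def\fD{{\mathfrak D}}
\def\fP{{\mathfrak P}}
\def\fU{{\mathfrak U}}
\def\fV{{\mathfrak V}}
\def\fX{{\mathfrak X}}
\def\fZ{{\mathfrak Z}}
\def\wt{\widetilde}
\def\wh{\widehat}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Hom}{Hom}
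\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\spe}{sp}

\title[Theorem B in top degree]{The Andreotti--Grauert theorems and Theorem B in top degree for rigid analytic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a separated rigid analytic space of dimension $n$, countable at infinity, has no coherent cohomology in degree $n$ if and only if none of its $n$-dimensional irreducible components is proper. There is no restriction on the characteristic, the singularities or the boundary, and the vanishing also holds for overconvergent sheaves on analytic domains. We deduce this non-Archimedean version of the theorems of Lichtenbaum and Malgrange--Siu from two other results: the Andreotti--Grauert finiteness and vanishing theorems for $q$-convex and $q$-complete rigid spaces, and the existence of strictly subharmonic exhaustion functions in every dimension.
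\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Two theorems of Kiehl govern the coherent cohomology of rigid analytic spaces. It is finite dimensional on proper spaces \cite{Ki1}, and on quasi-Stein spaces it vanishes in positive degrees \cite{Ki2}, a statement known as Theorem B. The second theorem was extended by Liu \cite{Liu} and by Maculan and Poineau \cite{MP}. Bambozzi \cite{Bam} recast its proof as the vanishing of a derived projective limit, with a view to the dagger spaces of Grosse-Kl\"onne \cite{GK}. Much less is known about spaces which are neither proper nor Stein.

In complex geometry such spaces are the subject of the theory of $q$-convexity of Andreotti and Grauert \cite{AG}. One case of the theory needs no convexity assumption at all. By theorems of Malgrange \cite{Mal} and Siu \cite{Siu}, an irreducible non-compact complex space of dimension $n$ has no coherent cohomology in degree $n$. The geometric reason is that it has a strictly subharmonic exhaustion function, as shown by Greene and Wu \cite{GW}, Ohsawa \cite{Oh} and Demailly \cite{Dem}. For algebraic varieties the corresponding vanishing is Lichtenbaum's theorem \cite{Kl}. For general rigid spaces we know of such a result only in dimension one, where it follows from the work of Fresnel and Matignon \cite{FM} and of Liu and van der Put \cite{LP}. Serre duality for smooth spaces without boundary (see \cite{Put}, \cite{Bey}, \cite{Soo}) controls the continuous linear forms on the top cohomology group, but these do not detect the closure of zero.

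In this work we settle the question in all dimensions. Our main result, Theorem \ref{thm:main}, says that \emph{a separated rigid space $X$ of dimension $n$, countable at infinity, satisfies $H^n(X,F)=0$ for all coherent sheaves $F$ if and only if it has no proper irreducible component of dimension $n$}. To prove it we define $q$-complete and $q$-convex rigid spaces, and we show that their coherent cohomology in degrees $>q$ is zero and finite dimensional, respectively (Theorem \ref{thm:AG}). Then we show that a space with no proper component of dimension $n$ is $(n-1)$-complete (Theorem \ref{thm:GW}). A consequence for dagger spaces is given in Corollary \ref{cor:dagger}.

It is customary to call a piecewise linear function semipositive when the line bundle which it defines on the special fibre of a formal model is nef (see for instance \cite{GR}). We ask instead that this line bundle be $q$-ample in the sense studied by Totaro \cite{Tot}. Twisting a formal model of $F$ by its powers does not change $F$, and plays the role of the Carleman weights of \cite{AV}. This gives a Runge theorem, after which one passes to the limit as in \cite{Ki2} and \cite{Bam}. The exhaustion functions are built by pushing negativity along paths, as in \cite{Dem}. The main difficulty is to perform one step of such a path, since there are no partitions of unity and no semistable models are available. This is done in Proposition \ref{prop:pole}.

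The paper is organized as follows. Section 2 fixes the notation and states the known results on which we rely. Section 3 contains the cohomological tools, including the Runge theorem. In section 4 we prove the Andreotti--Grauert theorems, construct the exhaustion functions and deduce the main result. The concluding section gives some applications, explains why Theorem \ref{thm:AG} does not extend to dagger spaces in all degrees, and ends with a question.

\section{Notation and terminology}

The following conventions hold throughout.

\begin{itemize}
\item $k$ is a field, complete for a non-trivial non-Archimedean absolute value, with valuation ring $k^\circ$ and residue field $\wt k$. We fix $\pi\in k$ with $0<|\pi|<1$.
\item Affinoid algebras are strictly affinoid, and $T_d=k\langle t_1,\dots,t_d\rangle$. We write $A^\circ$ for the ring of power-bounded elements of $A$ and $\wt A$ for its reduction.
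\item An \emph{analytic space} is a separated rigid space over $k$ which has a countable admissible affinoid covering each member of which meets only finitely many others. Equivalently, it is a separated strictly $k$-analytic Berkovich space which is countable at infinity (Theorem 1.6.1 of \cite{Ber2}). Points and topological notions refer to the Berkovich space.
\item $\cH(x)$ is the completed residue field of a point $x$ and $\wt\cH(x)$ is the residue field of $\cH(x)$. If $|f(x)|\le1$, then $\wt f(x)\in\wt\cH(x)$ is the class of $f(x)$. We put $|f|_S=\sup_{x\in S}|f(x)|$.
\item $Z^i(C)$ and $B^i(C)$ are the cocycles and coboundaries of a complex $C$.
\end{itemize}

The cohomology of a coherent sheaf $F$ is computed by the alternating \v Cech complex of any admissible affinoid covering. For a finite covering of a compact space $V$ this is a complex of Banach spaces. By the open mapping theorem the induced topology on $H^i(V,F)$, which need not be Hausdorff, is independent of the covering.

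\medskip
\paragraph{\textbf{Partially ample line bundles}} Here schemes are separated and of finite type over a field, and $q\ge0$.

\begin{defn}
A line bundle $L$ on a scheme $Z$ is \emph{$q$-ample} if for every coherent sheaf $G$ there is an $m_0$ such that $H^i(Z,G\otimes L^m)=0$ for all $i>q$ and $m\ge m_0$.
\end{defn}

This is called naive $q$-ampleness in \cite{Tot}. We do not require $Z$ to be proper. The property passes to closed subschemes. By d\'evissage it can be checked on the irreducible components of $Z$, with their reduced structure.

\begin{thm}[Lichtenbaum, see \cite{Kl}]\label{thm:licht}
If $Z$ is irreducible of dimension $n$ and not proper, then $H^n(Z,G)=0$ for every coherent sheaf $G$.
\end{thm}

\paragraph{\textbf{Affinoid algebras}} We use four known facts.

\begin{enumerate}
\item[(A1)] Let $A$ be an affinoid algebra which is an integral domain, let $W=\cM(A)$, and let $T_d\to A$ be finite and injective. Then $\wt A$ is finite over $\wt T_d$ and of pure dimension $d$. The Shilov boundary $\Gamma_W$ of $W$ is the fibre over the Gauss point, and reduction identifies it with the set of generic points of $\Spec\wt A$. For $x\in\Gamma_W$ the map $A\to\cH(x)$ is injective, $|\cH(x)^\times|/|k^\times|$ is finite, and $\wt\cH(x)$ is finite over $\wt k(t_1,\dots,t_d)$. See \S\S6.2--6.3 of \cite{BGR} and Proposition 2.4.4 of \cite{Ber1}. In particular, for any $S\subset\Gamma_W$ there is a $g\in A^\circ$ with $|g|=1$ on $S$ and $|g|<1$ on $\Gamma_W\setminus S$.
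\item[(A2)] If $k$ is algebraically closed and $B$ is a reduced affinoid algebra, there is a surjection $T_m\to B$ which maps $T_m^\circ$ onto $B^\circ$ (Theorem 6.4.3/1 of \cite{BGR}).
\item[(A3)] Let $(y_\lambda)$ be a family in $T_m^\circ$, each member of which is the product of a monomial and one of finitely many fixed series. If the reductions $\wt y_\lambda$ form a $\wt k$-basis of $\wt T_m$, then $(y_\lambda)$ is an orthonormal basis of $T_m$. This is Bosch's lifting theorem, which applies because the coefficients generate a bald subring of $k^\circ$ (\S2.3 of \cite{Bo}).
\item[(A4)] If $W$ is irreducible and $K$ is a complete extension of $k$, then each irreducible component of $W_K$ has dimension $\dim W$ and surjects onto $W$ (\S2.7 of \cite{Duc}).
\end{enumerate}

\paragraph{\textbf{Formal models}} A \emph{model} of an analytic space $X$ is an admissible formal $k^\circ$-scheme $\fX$ with generic fibre $X$ which has a countable covering by affine \emph{charts} $\fX_\alpha$, each meeting only finitely many others. Models exist and are separated, and on a model of a compact space every coherent sheaf on the generic fibre extends to a $k^\circ$-flat coherent sheaf (\cite{BL} and \S8.4 of \cite{Bo}). A compact space is proper if and only if the special fibre of one, or equivalently of every, model is proper (Corollary 4.4 of \cite{Tem}).

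We write $X_\alpha=\cM(A_\alpha)$ for the generic fibre of $\fX_\alpha$, and $Y=\fX\otimes\wt k$ for the special fibre. The irreducible components of $Y$ and the closures of the charts are quasi-compact, and each of these two families is locally finite. The specialization map $\spe\colon X\to Y$ is surjective. On $X_\alpha$ it factors through a finite morphism $\Spec\wt A_\alpha\to\fX_\alpha\otimes\wt k$.

\begin{defn}
A \emph{fractional ideal} on $\fX$ is an $\cO_\fX$-submodule $\cI\subset\cO_\fX[1/\pi]$ which is locally generated by finitely many functions $f_1,\dots,f_r$ without common zero on the generic fibre. It defines a continuous function $\varphi_\cI=\log\max_i|f_i|$ on $X$.
\end{defn}

Locally $\cI$ is a power of $\pi$ times a finitely generated open ideal. So it has a blow-up $\fX'\to\fX$, which is again a model, and $\cI\cO_{\fX'}$ is invertible and relatively ample. If $\cL$ is an invertible fractional ideal, we write $L$ for the line bundle $\cL\otimes\wt k$ on $Y$ and for its pull-backs.

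\section{Cohomology of formal models and projective limits}

We first give two criteria for $q$-ampleness. Then we transfer vanishing from the special fibre of a compact space to its generic fibre, and finally we pass to increasing unions of compact spaces.

\subsection{Two criteria for partial ampleness}

\begin{lemma}\label{lem:total}
If $L$ is $q$-ample on $Z$, then its pull-back under $p\colon\Spec_Z\bigoplus_{j\ge0}L^j\to Z$ is $q$-ample.
\end{lemma}
\begin{proof}
Let $G$ be a coherent sheaf on the source of $p$. Choose a coherent subsheaf $G_0\subset p_*G$ which generates $p_*G$ over $\bigoplus L^j$, and put $G_j=\sum_{a\le j}L^aG_0$ and $G_{-1}=0$. The sheaves $(G_j/G_{j-1})\otimes L^{-j}$ form a sequence of successive quotients of $G_0$, which stabilizes because $Z$ is noetherian. Hence there is an $m_0$ such that $H^i(Z,(G_j/G_{j-1})\otimes L^m)=0$ for all $i>q$, $m\ge m_0$ and $j\ge0$. Since cohomology commutes with increasing unions, $H^i(Z,p_*G\otimes L^m)=0$ in the same range. This suffices because $p$ is affine.
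\end{proof}

The next lemma is a variant of one half of Theorem 9.1 of \cite{Tot}.

\begin{lemma}\label{lem:degree_ample}
Let $L$ be a line bundle on an integral proper scheme $Z$ of dimension $n\ge1$. Let $p\colon P\to Z$ be surjective, with $P$ integral and projective of dimension $n$, and let $H$ be a nef line bundle on $P$. If $(p^*L\cdot H^{n-1})>0$, then $L$ is $(n-1)$-ample.
\end{lemma}
\begin{proof}
The dual of $H^n(Z,G\otimes L^m)$ is $H^0(Z,E\otimes L^{-m})$, where $E=\mathcal{H}om(G,\omega_Z)$ is torsion free because the dualizing sheaf $\omega_Z$ is. The torsion free quotient of $p^*E$ embeds in $M^{\oplus r}$ for some line bundle $M$ on $P$. So a non-zero section of $E\otimes L^{-m}$ gives a non-zero section of $M\otimes p^*L^{-m}$. It follows that $m(p^*L\cdot H^{n-1})\le(M\cdot H^{n-1})$, which bounds $m$.
\end{proof}

\subsection{From the special fibre to the generic fibre}

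In this subsection $\fV$ is a model of a compact space $V$, with special fibre $Y$. \v Cech complexes are taken with respect to a finite affine covering of $\fV$.

\begin{lemma}\label{lem:lift}
Let $C$ be the total \v Cech complex of a bounded complex $\cG^\bullet$ of $k^\circ$-flat coherent sheaves on $\fV$. If $H^i(Y,\cG^\bullet\otimes\wt k)$ has finite dimension $r$, then $H^i(C)$ is a subquotient of $(k^\circ)^r$.
\end{lemma}
\begin{proof}
By noetherian approximation, the reductions modulo $\pi$ of $\fV$, of its covering and of $\cG^\bullet$ are defined over a noetherian local subring $\Lambda$ of $k^\circ/\pi$ for which the inclusion is local. The maximal ideal of $\Lambda$ generates a principal ideal $(\varpi)$ of $k^\circ/\pi$, where $|\pi|\le|\varpi|<1$. So the residue field $\kappa$ of $\Lambda$ is a subfield of $k^\circ/\varpi$, and
\[ C/\varpi C=\bar C\otimes_\kappa k^\circ/\varpi \]
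for a complex $\bar C$ of $\kappa$-vector spaces. Tensoring with $\wt k$ shows that $\dim_\kappa H^i(\bar C)=r$.

Choose decompositions $\bar C^j=d\bar E^{j-1}\oplus\bar H^j\oplus\bar E^j$, with $d$ zero on $\bar H^j$ and injective on $\bar E^j$. Let $E^j$ and $H^j$ be the $\varpi$-adic completions of the free $k^\circ$-modules on bases of $\bar E^j$ and $\bar H^j$, and map them to $C^j$ by lifting these bases. The map
\[ E^{j-1}\oplus H^j\oplus E^j\to C^j,\qquad (a,h,e)\mapsto da+h+e, \]
is an isomorphism modulo $\varpi$ between complete torsion free modules, so it is an isomorphism. In particular $d$ is injective on $E^i$. Therefore $Z^i(C)/dE^{i-1}$, which surjects onto $H^i(C)$, embeds in $H^i\cong(k^\circ)^r$.
\end{proof}

We can now prove the Runge theorem. As in Oka's classical argument, a sublevel set is presented as a graph over $V$.

\begin{prop}\label{prop:runge}
Let $\cL$ be an invertible fractional ideal on $\fV$ and let $U=\{\varphi_\cL\le0\}$. Suppose that there is a closed subset $Y_+\subset Y$ such that $L$ is $q$-ample on $Y_+$ and $\cL\subset\cO_\fV$ outside $Y_+$. Let $F$ be a coherent sheaf on $V$ with $\dim H^{q+1}(V,F)<\infty$. Then
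\[ H^i(V,F)\to H^i(U,F) \]
is bijective for $i>q$ and has dense image for $i=q$.
\end{prop}
\begin{proof}
We use a covering on whose members $\cL$ is free. Let $C_V$ and $C_U$ be the \v Cech complexes of $F$ for the induced affinoid coverings of $V$ and $U$.

\emph{Step 1: the weights.} Let $\cF$ be a flat coherent model of $F$. Put $\cF_m=\cL^m\cF$ and $\cF'_m=\cF_m\cap\cF_{m+1}=\cL^m\cF'_0$. These are coherent subsheaves of $\cF[1/\pi]$. Let $C_m$ and $C'_m$ be their \v Cech complexes. The kernel and the cokernel of $\cF'_0\otimes\wt k\to\cF_1\otimes\wt k$ are supported on $Y_+$. We apply Lemma \ref{lem:lift} to $[\cF'_0\to\cF_1]\otimes\cL^m$, placed in degrees $-1$ and $0$, and find that for large $m$
\begin{equation}\label{eqn:cone}
H^i\bigl(\operatorname{Cone}(C'_m\to C_{m+1})\bigr)=0\qquad\text{for } i>q.
\end{equation}
After replacing $\cF$ by some $\cF_{m_0}$, this holds for all $m\ge0$.

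\emph{Step 2: a resolution of $C_U$.} Let $D$ be the cone of
\[ \delta\colon\bigoplus_{m\ge0}C'_m\to\bigoplus_{m\ge0}C_m, \]
where $\delta$ sends $a\in C'_m$ to $(a,-a)\in C_m\oplus C_{m+1}$. We use a hat for termwise $\pi$-adic completion, and a subscript $k$ for the subsequent inversion of $\pi$.

Consider an intersection of members of the covering. Let $g$ generate $\cL$ on it, and let $M$ be the module of sections of $F$ on its generic fibre. The rule $(g^mb_m)_m\mapsto\sum b_mt^m$ identifies the corresponding summand of either completed direct sum, after inverting $\pi$, with $M\langle t\rangle$. The map $\delta$ becomes multiplication by $1-g^{-1}t$. It is injective, as one sees on the lowest coefficient, and its cokernel $M\langle t\rangle/(t-g)$ is the module of sections of $F$ on $\{|g|\le1\}$. Hence summing the components in the $C_m$ gives a continuous quasi-isomorphism
\[ \sigma\colon\wh D_k\to C_U. \]
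The restriction of $\sigma$ to $D_k$ factors through a morphism of complexes $D_k\to C_V$. On the subcomplex $(C_0)_k=C_V$ the map $\sigma$ is the restriction map.

\emph{Step 3: the quotient $Q=D/C_0$.} This complex has torsion free terms, and it has an exhaustive increasing filtration whose graded pieces are the cones in \eqref{eqn:cone}. So $Q_k$ is acyclic and $H^i(Q)=0$ for $i>q$. Then also $H^i(Q/\pi Q)=0$ for $i>q$. Thus a cocycle $z$ of $\wh Q$ of degree $>q$ can be written as $z=da+\pi z'$ with $z'$ a cocycle. Iterating, we get $H^i(\wh Q)=0$ for $i>q$.

Moreover $Z^q(Q)$ is dense in $Z^q(\wh Q)$. Indeed, given $z\in Z^q(\wh Q)$ and $\nu\ge1$, choose $y\in Q^q$ congruent to $z$ modulo $\pi^\nu$. Then $dy=\pi^\nu w$ with $w\in Z^{q+1}(Q)$. We have $w=dv$ for some $v\in Q^q$, and $y-\pi^\nu v$ is a cocycle congruent to $z$.

\emph{Step 4: conclusion.} Termwise we have $\wh D_k=C_V\oplus\wh Q_k$, with differential $d(a,r)=(da+\partial r,dr)$ for a continuous map $\partial$. Since $Q_k$ is acyclic, $\partial$ maps $Z^q(Q_k)$ into $B^{q+1}(C_V)$. The latter space is closed by the open mapping theorem, because $H^{q+1}(V,F)$ is finite dimensional. So $\partial$ also maps $Z^q(\wh Q_k)$ into it. In other words, the connecting map $H^q(\wh Q_k)\to H^{q+1}(V,F)$ is zero. By Steps 2 and 3, the long exact sequence now gives the bijectivity for $i>q$.

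Finally let $(a,r)\in Z^q(\wh D_k)$, and choose $r_\nu\in Z^q(Q_k)$ tending to $r$. The elements $\partial(r-r_\nu)\in B^{q+1}(C_V)$ tend to zero. By the open mapping theorem they are of the form $db_\nu$ with $b_\nu\to0$. The pairs $(a+b_\nu,r_\nu)$ are cocycles of $D_k$ which tend to $(a,r)$, and their images under $\sigma$ come from $Z^q(C_V)$. This proves the density.
\end{proof}

\subsection{Projective limits}

The passage to the limit is Kiehl's argument.

\begin{lemma}\label{lem:limit}
Let $U_0\subset U_1\subset\cdots$ be an admissible covering of $X$ by compact analytic domains and let $F$ be a coherent sheaf. Suppose that all the maps $H^i(U_{j+1},F)\to H^i(U_j,F)$ are bijective for $i>q$ and have dense image for $i=q$. Then the same is true of the maps $H^i(X,F)\to H^i(U_j,F)$.
\end{lemma}
\begin{proof}
Choose finite affinoid coverings of the $U_j$, each a subfamily of the next. Their \v Cech complexes $C_j$ form a projective system with surjective transition maps, whose limit computes the cohomology of $X$. This gives exact sequences
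\[ 0\to\varprojlim\nolimits^1H^{i-1}(U_j,F)\to H^i(X,F)\to\varprojlim H^i(U_j,F)\to0. \]
The image of $Z^q(C_{j+1})\to Z^q(C_j)$ contains $B^q(C_j)$, so it is dense. By the Mittag-Leffler lemma for complete metrizable groups (Theorem 3.2.1 of \cite{Wen}), $\varprojlim^1Z^q(C_j)=0$ and $\varprojlim Z^q(C_j)$ has dense image in each $Z^q(C_j)$. Since $\varprojlim^1$ is right exact, $\varprojlim^1H^q(U_j,F)=0$. The lemma follows.
\end{proof}

\section{Theorem B for $q$-complete spaces and in top degree}

We start with the spaces to which the previous section applies. A function $\varphi$ on $X$ is an \emph{exhaustion} if all the sets $\{\varphi\le c\}$ are compact.

\begin{defn}\label{defn:q}
An analytic space $X$ is \emph{$q$-complete} if it has a model $\fX$ with an invertible fractional ideal $\cL$ such that $\varphi_\cL$ is an exhaustion and $L$ is $q$-ample on every irreducible component of the special fibre. It is \emph{$q$-convex} if the same holds with the possible exception of finitely many proper components of the special fibre.
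\end{defn}

We follow the numbering used for $q$-ampleness, so that Theorem B is the case $q=0$. Our $q$ corresponds to $q+1$ in \cite{AG}.

\subsection{The theorems of Andreotti and Grauert}

\begin{thm}\label{thm:AG}
Let $F$ be a coherent sheaf on an analytic space $X$ and let $i>q$. If $X$ is $q$-convex, then $H^i(X,F)$ is finite dimensional. If $X$ is $q$-complete, then $H^i(X,F)=0$.
\end{thm}
\begin{proof}
Let $\fX$ and $\cL$ be as in Definition \ref{defn:q}, and let $E\subset Y$ be the union of the exceptional components. In the $q$-complete case we take $E$ to be empty. After multiplying $\cL$ by a power of $\pi$, we may suppose that $\cL\subset\cO_\fX$ on an open neighbourhood $\Omega$ of $E$.

For $j\ge0$ let $\fU_j$ be the open part of the blow-up of $\cO_\fX+\pi^j\cL$ on which this ideal is generated by $1$. It is a model of the compact domain $U_j=\{\varphi_{\pi^j\cL}\le0\}$, and $\fU_j\to\fX$ is an isomorphism over $\Omega$. Over an affine open $\Spf\cA$ on which $\cL$ has a generator $g$, its ring of functions is topologically generated over $\cA$ by $\pi^jg$. Hence its special fibre $Y_j$ is a closed subscheme of $\Spec_Y\bigoplus_{m\ge0}L^m$.

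Let $Z$ be an integral closed subscheme of $Y_j$. If $Z$ lies over $E$, it is proper. Otherwise it lies over a component of $Y$ on which $L$ is $q$-ample, and then $L$ is $q$-ample on $Z$ by Lemma \ref{lem:total}. Let $\cF$ be a flat coherent model of $F$ on $\fU_j$. By d\'evissage, for $i>q$ and large $m$, the group $H^i(Y_j,\cL^m\cF\otimes\wt k)$ is finite dimensional, and it is zero if $E$ is empty. As $\cL^m\cF$ is also a model of $F$, Lemma \ref{lem:lift} gives the same conclusions for $H^i(U_j,F)$.

Now Proposition \ref{prop:runge} applies to the ideal $\pi^j\cL$ on $\fU_{j+1}$, with $Y_+$ the complement of the preimage of $\Omega$. So the admissible covering $(U_j)$ satisfies the hypothesis of Lemma \ref{lem:limit}, and $H^i(X,F)\cong H^i(U_0,F)$ for $i>q$.
\end{proof}

\subsection{Functions with a pole on the Shilov boundary}

Let $A$ be an affinoid algebra, let $x\in\cM(A)$, and let $f\in A$ satisfy $|f(x)|\le1$. We say that $f$ \emph{has a pole at $x$} if $\wt f(x)$ is not integral over the image of $\wt A$ in $\wt\cH(x)$. For example, on the annulus $|\pi|\le|t|\le1$ the function $t/\pi$ has a pole at the Shilov point with $|t|=|\pi|$.

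\begin{prop}\label{prop:pole}
Let $W$ be an irreducible component of $\cM(A)$, and let $S$ be a non-empty subset of $\Gamma_W$ with $S\ne\Gamma_W$. Then there is an $f\in A$ which vanishes at all points of the other irreducible components, satisfies $|f|_S\le1$, and has a pole at some point of $S$.
\end{prop}
\begin{proof}
\emph{Step 1: $k$ is algebraically closed and $A$ is a domain.} Suppose that there is no such $f$. Fix a finite injection $T_d\to A$. Choose $g\in A^\circ$ with $|g|=1$ on $S$ and $|g|<1$ on $\Gamma_W\setminus S$, and put $B=A\langle g^{-1}\rangle$. This is a reduced affinoid algebra with $\wt B=\wt A[\wt g^{-1}]$ (see 7.2.6/3 and 7.3.2/10 of \cite{BGR}), so its Shilov boundary is $S$. In particular $A\subset B$ and $\wt B\subset\prod_{x\in S}\wt\cH(x)$.

By our assumption, the image of $A\cap B^\circ$ in $\wt B$ lies in the integral closure of $\wt T_d$ in this product. That closure is a finite $\wt T_d$-module. So the image is generated over $\wt T_d$ by the classes of finitely many elements $a_1,\dots,a_r\in A\cap B^\circ$. We claim that
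\begin{equation}\label{eqn:gen}
A\cap B^\circ=T_d^\circ a_1+\dots+T_d^\circ a_r.
\end{equation}

By (A2) there is a surjection $\rho\colon T_m\to B$ with $\rho(T_m^\circ)=B^\circ$. After adding variables we may suppose that $\rho$ extends the given map on $T_d\subset T_m$. The kernel of $\wt T_m\to\wt B$ is then the reduction of $\ker\rho\cap T_m^\circ$. Choose $h_1,\dots,h_s\in\ker\rho\cap T_m^\circ$ whose reductions generate this kernel, and lifts $b_i\in T_m^\circ$ of the $a_i$. Let $M=\rho^{-1}(A)$ and let $\wt M\subset\wt T_m$ be the reduction of $M\cap T_m^\circ$. It is spanned over $\wt k$ by the reductions of the series
\[ t^\mu b_i\quad(t^\mu\text{ a monomial of }T_d),\qquad t^\nu h_j\quad(t^\nu\text{ a monomial of }T_m). \]
Select among these series a family $(y_\lambda)$ which reduces to a basis of $\wt M$, and complete that basis to a basis of $\wt T_m$ by a family of monomials $(z_\kappa)$. By (A3), the $y_\lambda$ and $z_\kappa$ together form an orthonormal basis of $T_m$.

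Let $f\in A\cap B^\circ$ and lift it to $e\in T_m^\circ$. Write $e=e_1+e_2$, with $e_1$ in the closed span of the $y_\lambda$ and $e_2$ in the closed span of the $z_\kappa$. Grouping terms, we have
\[ e_1=\sum_i\tau_ib_i+\sum_j\tau'_jh_j,\qquad \tau_i\in T_d^\circ,\quad\tau'_j\in T_m^\circ. \]
So $e_1\in M$, and hence $e_2\in M$. If $e_2$ were non-zero, a scalar multiple of norm one would reduce to a non-zero element of $\wt M$ in the span of the $\wt z_\kappa$, which is impossible. Thus $f=\sum\tau_ia_i$, proving \eqref{eqn:gen}.

By \eqref{eqn:gen}, the functions $f\in A$ with $|f|_S\le1$ are uniformly bounded on $W$. Choose $u\in A^\circ$ with $|u|=1$ on $\Gamma_W\setminus S$ and $|u|_S<1$, and $c\in k^\times$ with $|u|_S\le|c|<1$. The powers of $u/c$ give a contradiction.

\emph{Step 2: over any field, it is enough to treat the reduced space $W$.} Suppose that the assertion holds for $W$, and lift the resulting function to $f\in A$. Then $|f|_S\le1$ and $f$ has a pole at some $x\in S$. Choose $h\in A$ which vanishes on the other components but not identically on $W$, so that $h(x)\ne0$. Multiply $h$ by a high power of a function which has absolute value $1$ at $x$ and $<1$ on the rest of $\Gamma_W$. Then replace it by a scalar multiple of a power. In this way we arrange that $|h|_S=|h(x)|=1$.

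The integral closure of the image of $\wt A$ in $\wt\cH(x)$ is a normal noetherian domain with fraction field $\wt\cH(x)$. So there is a discrete valuation $v$ of $\wt\cH(x)$, non-negative on this domain, with $v(\wt f(x))<0$. For large $\nu$ the function $hf^\nu$ therefore has a pole at $x$, and it has the other required properties.

\emph{Step 3: the general case.} By Step 2 we may suppose that $A$ is a domain. Let $K$ be a completed algebraic closure of $k$, let $p\colon W_K\to W$ be the projection, and let $W'$ be an irreducible component of $W_K$. The Gauss point of a polydisk over $k$ has a unique preimage over $K$. So (A1) and (A4) show that $\Gamma_{W'}=W'\cap p^{-1}(\Gamma_W)$ and that this set surjects onto $\Gamma_W$. We may thus apply Steps 1 and 2 over $K$ to the subset $W'\cap p^{-1}(S)$ of $\Gamma_{W'}$. We obtain a function $f$ on $W_K$ with $|f|\le1$ on $p^{-1}(S)$ and with a pole at some $x'\in p^{-1}(S)$.

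These two properties persist if we add a function of supremum seminorm $<1$. The separable closure of $k$ is dense in $K$, so we may suppose that $f\in A\otimes_kk'$ for a finite Galois extension $k'/k$. The coefficients of $\prod_{\gamma\in\operatorname{Gal}(k'/k)}(t-\gamma f)$ lie in $A$ and are bounded by $1$ on $S$. One of them has a pole at $p(x')$, since otherwise $\wt f(x')$ would be integral over $\wt A$.
\end{proof}

\subsection{Subharmonic exhaustion functions}

In this subsection $X$ has dimension $n\ge1$, and we fix a model $\fX$ with charts $\fX_\alpha$ indexed by natural numbers. For $x\in X$ let $Y_x$ be the closure of $\spe(x)$ in $Y$, with its reduced structure. We put
\[ \Sigma=\{x\in X\mid\dim Y_x=n\}, \]
and we call $x\in\Sigma$ \emph{inner} if $Y_x$ is proper.

Let $X'$ be the generic fibre of any affine open subset of $\fX$. By (A1), $\dim Y\le n$ and $\Sigma\cap X'$ is the disjoint union of the finite sets $\Gamma_W$, where $W$ runs through the $n$-dimensional irreducible components of $X'$. A point of $\Gamma_W$ lies on no other component of $X'$.

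We define a degree at each inner point $x$, which plays the role of the Laplacian. Using Chow's lemma, fix a normal projective variety $P_x$ over $\wt k$ with function field $\wt\cH(x)$ such that the rational map to $Y_x$ is a morphism. Fix also an ample line bundle $H_x$ on $P_x$. Given a fractional ideal $\cI$, choose a blow-up $\fX'\to\fX$ on which $\cL=\cI\cO_{\fX'}$ is invertible. The closure $Y'_x$ of the specialization of $x$ in $\fX'$ is proper. So there is a birational morphism $P'\to P_x$, with $P'$ a projective variety, such that the rational map from $P'$ to $Y'_x$ is a morphism. We set
\[ \deg_x\cI=(L\cdot H_x^{n-1}), \]
computed on $P'$. By the projection formula this does not depend on $\fX'$ and $P'$. It is additive for products of fractional ideals, and it is zero if $\cI=\cO_\fX$ near $Y_x$. Hence it is also additive for locally finite infinite products.

\begin{lemma}\label{lem:positive}
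Let $x$ be inner and let $\cI\supset\cO_\fX$ be a fractional ideal with $\varphi_\cI(x)=0$. Then $\deg_x\cI\ge0$. The inequality is strict if $x\in X_\alpha$ and some $f\in\cI(\fX_\alpha)$ has a pole at $x$.
\end{lemma}
\begin{proof}
Since $\varphi_\cI(x)=0$, the section $1$ generates $\cL$ at the generic point of $Y'_x$. So it defines a non-zero section $s$ of $L$ on $P'$, and $\deg_x\cI=(\operatorname{div}(s)\cdot H_x^{n-1})\ge0$.

Suppose that $f$ has a pole at $x$. The preimage of $\fX_\alpha$ in $P_x$ is proper over the affine scheme $\fX_\alpha\otimes\wt k$, so its regular functions are integral over the image of $\wt A_\alpha$. Thus $\wt f(x)$ is not regular on it. By normality, $\wt f(x)$ has negative order along a prime divisor $\Delta\subset P_x$ whose generic point lies over $\fX_\alpha$. Over $\fX_\alpha$ the section $\wt f(x)s$ is regular, because it is induced by $f$. Hence $s$ vanishes along the strict transform of $\Delta$ in $P'$, and $\deg_x\cI\ge(\Delta\cdot H_x^{n-1})>0$.
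\end{proof}

\begin{lemma}\label{lem:extend}
For each $f\in A_\alpha$ there is a fractional ideal $\cI\supset\cO_\fX$ which is generated by $1$ and $f$ on $\fX_\alpha$ and equals $\cO_\fX$ outside the closure $\overline{\fX}_\alpha$. The function $\varphi_\cI$ vanishes on $\Sigma\setminus X_\alpha$.
\end{lemma}
\begin{proof}
Choose $\nu\ge1$ with $\pi^\nu f\in\cO(\fX_\alpha)$, and a quasi-compact open set $\fV\supset\overline{\fX}_\alpha$. The sheaf $\pi^{-\nu}\cO_\fV/\cO_\fV$ is quasi-coherent on the scheme $\fV\otimes k^\circ/\pi^\nu$, whose underlying space is noetherian. On the open set $\fX_\alpha\sqcup(\fV\setminus\overline{\fX}_\alpha)$ consider the submodule which is generated by $f$ on the first part and is zero on the second. It extends to a quasi-coherent submodule of finite type on $\fV$ (Tag 01PF of \cite{St}). We take its preimage in $\pi^{-\nu}\cO_\fV$ and extend it by $\cO_\fX$. If $z\in\Sigma\setminus X_\alpha$, then $\spe(z)$ is a generic point of $Y$ outside $\fX_\alpha$, and hence outside $\overline{\fX}_\alpha$. So $\varphi_\cI(z)=0$.
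\end{proof}

We make $\Sigma$ into a locally finite graph. Two distinct points are \emph{adjacent} if they lie in $\Gamma_W$ for the same $n$-dimensional irreducible component $W$ of some $X_\alpha$.

\begin{lemma}\label{lem:step}
Let $x$ be inner and let $y$ be adjacent to $x$. There is a fractional ideal $\cI_{x,y}\supset\cO_\fX$, equal to $\cO_\fX$ outside $\overline{\fX}_\alpha$ for some $\alpha$ with $x\in X_\alpha$, such that
\[ \deg_x\cI_{x,y}>0,\qquad \deg_z\cI_{x,y}\ge0\quad\text{for all inner } z\ne y. \]
\end{lemma}
\begin{proof}
Let $x,y\in\Gamma_W$, with $W$ a component of $X_\alpha$. Apply Proposition \ref{prop:pole} to $S=\Gamma_W\setminus\{y\}$, remove from $S$ a point at which the resulting function has a pole, and repeat until $S$ is empty. Reversing the order of removal, we get an enumeration $\Gamma_W\setminus\{y\}=\{x_1,\dots,x_r\}$ and functions $f_1,\dots,f_r\in A_\alpha$. The function $f_j$ has a pole at $x_j$, is bounded by $1$ at $x_1,\dots,x_j$, and vanishes on the other components of $X_\alpha$.

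Let $\cI_j$ be the ideal attached to $f_j$ by Lemma \ref{lem:extend}. By Lemma \ref{lem:positive}, it has non-negative degree at the inner points among $x_1,\dots,x_j$ and at all inner points outside $\Gamma_W$. It has positive degree at $x_j$ if $x_j$ is inner. Choose positive integers $e_1,\dots,e_r$ successively so that $\sum_{i\le j}e_i\deg_{x_j}\cI_i>0$ whenever $x_j$ is inner. Then $\cI_{x,y}=\prod_j\cI_j^{e_j}$ has the required properties.
\end{proof}

We call a connected component of the graph $\Sigma$ \emph{closed} if it is finite and all its vertices are inner.

\begin{lemma}\label{lem:closed}
The number of closed components of $\Sigma$ is at most the number of proper $n$-dimensional irreducible components of $X$.
\end{lemma}
\begin{proof}
Let $G$ be a connected component of $\Sigma$. Let $Z_\alpha$ be the union of the $n$-dimensional irreducible components $W$ of $X_\alpha$ with $\Gamma_W\subset G$. An $n$-dimensional irreducible component $W'$ of $X_\alpha\cap X_\beta$ lies in a unique component $W$ of $X_\alpha$, and $\Gamma_{W'}\subset\Sigma\cap W=\Gamma_W$. So $Z_\alpha\cap X_\beta$ is the union of those $W'$ with $\Gamma_{W'}\subset G$. This description is symmetric in $\alpha$ and $\beta$. Hence the $Z_\alpha$ glue to a closed analytic subset $Z\subset X$ of pure dimension $n$, with $Z\cap\Sigma=G$.

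By (A1) we have $\spe(Z)=\bigcup_{x\in G}Y_x$. If $G$ is closed, this set is proper over $\wt k$. It underlies the special fibre of the schematic closure of $Z$ in $\fX$, so $Z$ is proper. The irreducible components of $Z$ are then proper $n$-dimensional components of $X$. Each of them meets $\Sigma$, so different $G$ give different components.
\end{proof}

\begin{thm}\label{thm:GW}
Let $X$ be an analytic space of dimension $n\ge1$. If $X$ has no proper irreducible component of dimension $n$, then it is $(n-1)$-complete. If it has finitely many, then it is $(n-1)$-convex.
\end{thm}
\begin{proof}
Let $\Sigma_0$ be the union of the closed components of $\Sigma$. By Lemma \ref{lem:closed} it is empty in the first case and finite in the second. Let $\Sigma_1$ be the set of inner points outside $\Sigma_0$.

\emph{Step 1: paths.} For each $x\in\Sigma_1$ we choose a path $x=x_0,x_1,\dots$ without repeated vertices, which either is infinite and consists of inner points, or stops at its first vertex that is not inner. We claim that this can be done so that each vertex lies on only finitely many paths. This is clear in a finite component which is not closed. In an infinite component $G$, let $G_r$ be the ball of radius $r$ about a fixed vertex, with $G_{-1}=\emptyset$. For $x\in G$ let $r(x)\ge-1$ be the largest $r$ such that $x$ lies in an infinite component of $G\setminus G_r$. By K\"onig's lemma that component contains an infinite path from $x$, which we stop at the first vertex that is not inner, if there is one. Since $G\setminus G_r$ has finitely many components, only finitely many $x$ have $r(x)<r$. This proves the claim.

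\emph{Step 2: the ideal.} For $x\in\Sigma_1$ take the product over the edges of its path,
\[ \cJ_x=\prod_j\cI_{x_j,x_{j+1}}^{e_j}. \]
The $j$-th factor can have negative degree only at $x_{j+1}$. If $x_{j+1}$ is inner, there is a next factor, and it has positive degree there. So the exponents $e_j\ge1$ can be chosen successively in such a way that $\cJ_x$ has non-negative degree at every inner point and positive degree at $x$.

Let $\mathcal E_\alpha$ be the ideal attached by Lemma \ref{lem:extend} to the constant $\pi^{-\alpha}\in A_\alpha$. We put
\[ \cI=\prod_\alpha\mathcal E_\alpha\cdot\prod_{x\in\Sigma_1}\cJ_x^{m_x}, \]
where $m_x$ is a positive integer larger than $-\deg_x\prod_\alpha\mathcal E_\alpha$. All these products are locally finite, by Step 1 and the local finiteness of the family $(\overline{\fX}_\alpha)$. So $\cI$ is a fractional ideal, and $\deg_x\cI>0$ for all $x\in\Sigma_1$. Every factor contains $\cO_\fX$. Hence $\varphi_\cI\ge\alpha\log|\pi|^{-1}$ on $X_\alpha$, and $\varphi_\cI$ is an exhaustion.

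\emph{Step 3: ampleness.} Let $b\colon\fX'\to\fX$ be the blow-up of $\cI$ and let $\cL=\cI\cO_{\fX'}$, so that $\varphi_\cL=\varphi_\cI$. Let $Z$ be a reduced irreducible component of the special fibre of $\fX'$. There are three cases.

If $\dim Z<n$, or if $Z$ is not proper, then every line bundle on $Z$ is $(n-1)$-ample, by Grothendieck's vanishing theorem and Theorem \ref{thm:licht}.

If $\dim b(Z)<n$, let $G$ be a coherent sheaf on $Z$. Since $L$ is relatively ample, for large $m$ we have $H^n(Z,G\otimes L^m)=H^n(b(Z),b_*(G\otimes L^m))=0$. So $L$ is $(n-1)$-ample on $Z$.

In the remaining case $Z$ is proper and $\dim b(Z)=n$. Choose $x\in X$ specializing to the generic point of $Z$. Then $Y_x=b(Z)$, so $x$ is inner, and $Z=Y'_x$. If $x\in\Sigma_1$, then $\deg_x\cI>0$ and $L$ is $(n-1)$-ample on $Z$ by Lemma \ref{lem:degree_ample}.

The only possible exceptions are therefore the proper components $Y'_x$ with $x\in\Sigma_0$.
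\end{proof}

\subsection{The Theorem B in top degree}

For the converse implications we need one more lemma. It is a consequence of duality, and is well known for smooth spaces (\cite{Put}, \cite{Bey}).

\begin{lemma}\label{lem:proper}
A reduced irreducible proper analytic space $Z$ of dimension $n$ carries a coherent sheaf $F$ with $H^n(Z,F)\ne0$.
\end{lemma}
\begin{proof}
Let $\fZ$ be a model and put $R_\nu=k^\circ/\pi^\nu$. The morphism $f_\nu\colon\fZ\otimes R_\nu\to\Spec R_\nu$ is proper, flat and finitely presented. Let $\omega_\nu=\cH^{-n}(f_\nu^!R_\nu)$. We use two statements of Grothendieck duality (Tag 0E2S of \cite{St}; see also \S2 of \cite{Zav}). First, $\omega_\nu$ represents the functor $\cG\mapsto\Hom_{R_\nu}(H^n(\fZ\otimes R_\nu,\cG),R_\nu)$ on quasi-coherent sheaves. Second, if $\Spf\cA\subset\fZ$ is open and $T_n^\circ\to\cA$ is finite, the module of sections of $\omega_\nu$ there is $\Hom_{T_n^\circ}(\cA,T_n^\circ/\pi^\nu)$. Both descriptions are compatible with the maps $R_{\nu+1}\to R_\nu$.

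Every non-empty affine open set admits such a finite map, by lifting a Noether normalization of its special fibre, and the map is injective since $\dim Z=n$. So the finite $\cA$-module $\Omega=\Hom_{T_n^\circ}(\cA,T_n^\circ)$ is non-zero. There are exact sequences
\[ 0\to\Omega/\pi^\nu\Omega\to\Hom_{T_n^\circ}(\cA,T_n^\circ/\pi^\nu)\to\Ext^1_{T_n^\circ}(\cA,T_n^\circ)[\pi^\nu]\to0, \]
in which the transition maps on the right are multiplication by $\pi$. The ring $T_n^\circ$ is coherent and its finite modules have bounded $\pi$-torsion (\S7.3 of \cite{Bo}). So the system on the right is pro-zero. It follows that $\omega=\varprojlim\omega_\nu$ is the coherent sheaf given locally by $\Omega$, and that $\omega/\pi\omega\to\omega_1$ is injective and non-zero.

The trace maps of the $\omega_\nu$ give a linear form $H^n(\fZ,\omega)\to k^\circ$. Its reduction modulo $\pi$ is non-zero, by the universal property of $\omega_1$ and the surjectivity of $H^n(\fZ,\omega)\to H^n(\fZ,\omega/\pi\omega)$. Hence $H^n(\fZ,\omega)[1/\pi]\ne0$, and we take for $F$ the generic fibre of $\omega$.
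\end{proof}

\begin{thm}\label{thm:main}
For an analytic space $X$ of dimension $n\ge1$ the following conditions are equivalent:
\begin{enumerate}
\item $X$ has no proper irreducible component of dimension $n$;
\item $X$ is $(n-1)$-complete;
\item $H^n(X,F)=0$ for every coherent sheaf $F$.
\end{enumerate}
Likewise, $X$ has finitely many proper irreducible components of dimension $n$ if and only if it is $(n-1)$-convex, if and only if $H^n(X,F)$ is finite dimensional for every coherent sheaf $F$.
\end{thm}
\begin{proof}
In both statements the first condition implies the second by Theorem \ref{thm:GW}, and the second implies the third by Theorem \ref{thm:AG}. For each proper $n$-dimensional component $Z$, let $F_Z$ be the direct image on $X$ of the sheaf given by Lemma \ref{lem:proper}. The components form a locally finite family, so $F=\bigoplus_ZF_Z$ is coherent. The space $H^n(X,F)$ contains the direct sum of the non-zero spaces $H^n(X,F_Z)$. So the third condition implies the first.
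\end{proof}

On a space without boundary a coherent sheaf can be regarded as a sheaf on the underlying Berkovich topological space, with the same cohomology (Propositions 1.3.4 and 1.3.6 of \cite{Ber2}). Its topological restriction $F|_S$ to a closed subset $S$ is the sheaf of overconvergent sections along $S$. When $S$ is a locally finite union of affinoid domains, $H^i(S,F|_S)$ is the coherent cohomology of the corresponding dagger space.

\begin{cor}\label{cor:dagger}
Let $X$ be an analytic space without boundary of dimension $n\ge1$. Let $S\subset X$ be a closed subset which contains no proper $n$-dimensional irreducible component of $X$. Then $H^n(S,F|_S)=0$ for every coherent sheaf $F$ on an open neighbourhood of $S$.
\end{cor}
\begin{proof}
Since $X$ is paracompact, $H^n(S,F|_S)$ is the direct limit of the groups $H^n(\Omega,F)$ over the open neighbourhoods $\Omega$ of $S$ (Th\'eor\`eme II.4.11.1 of \cite{God}). Choose a point outside $S$ on each proper $n$-dimensional component of $X$. These points form a closed set. By Urysohn's lemma, the $\Omega$ which avoid this set and are countable at infinity are cofinal. A proper $n$-dimensional component of such an $\Omega$ would be closed in $X$, hence a component of $X$, which is impossible. So $H^n(\Omega,F)=0$ by Theorem \ref{thm:main}.
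\end{proof}

\section{Conclusions}

For $n=1$ Theorem \ref{thm:main} recovers Theorem B for curves without proper components. If $X$ is smooth, connected and not proper, of dimension $n$, then $H^i(X,\Omega_X^j)=0$ for $i\ge n$. The Hodge spectral sequence gives $H^{2n}_{\mathrm{dR}}(X)=0$, whether or not $X$ has a boundary. If moreover $n=2$, the groups $H^2(X,T_X)$ and $H^2(X,\mathcal{E}nd\,E)$ vanish. So the infinitesimal deformations of $X$, and of any vector bundle $E$ on it, are unobstructed.

The next example shows that Definition \ref{defn:q} can be checked in natural situations for all values of $q$.

\begin{exa}
Let $\fP$ be a model of a proper space $P$, with special fibre $P_s$. Let $\fD\subset\fP$ be an effective Cartier divisor, flat over $k^\circ$, with fibres $D$ and $D_s$. Suppose that $N=\cO(\fD)|_{D_s}$ is $q$-ample. We claim that $X=P\setminus D$ is $q$-convex, and that it is $q$-complete if $\cO(\fD)$ is $q$-ample on $P_s$.

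Over an affine open set $\Spf\cA$ on which $\fD$ has equation $s$, a model of $X$ is obtained from the rings
\[ \cA\langle v_0\rangle/(sv_0-\pi),\qquad\cA\langle u_j,v_j\rangle/(s-\pi^ju_j,\,u_jv_j-\pi)\quad(j\ge1) \]
by gluing along $v_{j-1}u_j=1$. The special fibre is the union of $P_s$ and a chain of $\mathbb P^1$-bundles $p\colon E_j\to D_s$, for $j\ge1$. The fractional ideal $\cL=\prod_{j\ge0}(1,\pi^j/s)$ is invertible and $\varphi_\cL$ is an exhaustion. On $P_s$ we have $L=\cO(\fD)$. On $E_j$ we have $L=\cO(1)\otimes p^*N^j$, where $\cO(1)$ comes from the factor $(1,\pi^j/s)$. The generator $1$ of this factor gives a section $t$ of $\cO(1)$ whose zero scheme $\Delta$ is isomorphic to $D_s$, with $\cO(1)|_\Delta=N$.

It remains to see that $L$ is $q$-ample on $E_j$. It is $q$-ample on $\Delta$, so we need only consider coherent sheaves $G$ on which $t$ is injective. Fix $m_0\ge0$ with $R^1p_*G(m_0)=0$. For $m\ge m_0$ the sheaf $G\otimes L^m$ is a successive extension of $G(m_0)\otimes p^*N^{jm}$ and the sheaves $G|_\Delta\otimes N^{a+jm}$ with $m_0<a\le m$. For large $m$ none of these has cohomology in degree $>q$. This proves the claim.

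In particular affine space is $0$-complete. For another instance, suppose that $\wt k$ has characteristic zero. Let $Z$ be a smooth closed subscheme of codimension $r$ in a smooth projective $k^\circ$-scheme $Q$, with ample normal bundle on the special fibre. On the special fibre of the blow-up of $Z$, the exceptional divisor has $(r-1)$-ample normal bundle (\S4 of \cite{Ott}). So $H^i((Q_k\setminus Z_k)^{\mathrm{an}},F)$ is finite dimensional for $i\ge r$ and every coherent analytic sheaf $F$, algebraic or not.
\end{exa}

\begin{rmk}
Corollary \ref{cor:dagger} is confined to the top degree for a reason. Let $X$ be the product of the affine line and the closed dagger unit disk, whose associated rigid space is $0$-complete. A function $f=\sum a_{ij}z^iw^j$ on $X$ satisfies $\sup|a_{ij}|R^{2i}<\infty$ for all $R$, and $\sup|a_{ij}|\rho^{2j}<\infty$ for some $\rho>1$. Taking geometric means gives $\sup|a_{ij}|R^i\rho^j<\infty$ for all $R$. So the series $f(\pi^{-m},w)$, for $m\ge0$, all converge on the same disk $|w|<\rho$. A sequence of overconvergent series whose radii of convergence tend to $1$ therefore defines a function on the closed subspace $\bigcup_m\{z=\pi^{-m}\}$ which does not extend to $X$. Hence the ideal of this subspace has non-zero $H^1$. In particular the main theorem of \cite{Bam}, which includes this space, does not hold as stated there. We have used only the point of view of that paper, and none of its results.
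\end{rmk}

Theorem \ref{thm:main} shows that the converse of Theorem \ref{thm:AG} holds for $q=n-1$. We do not know what happens in the intermediate degrees.

\begin{open}
Let $X$ be an analytic space without boundary of dimension $n$, and let $0<q<n-1$. If $H^i(X,F)=0$ for all $i>q$ and all coherent sheaves $F$, is $X$ necessarily $q$-complete?
\end{open}

\end{document}
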